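# Fast inversion of multilevel Toeplitz matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Toeplitz systems can be solved in nearly linear time, and it is a long-standing question whether the same holds for their analogues in two or more dimensions. This paper shows that a $d$-level Toeplitz matrix of order $N$ can be inverted to high accuracy for the cost of one matrix product of order $N^{1-1/d}$, up to logarithmic factors. For two levels this lowers the exponent from $(\omega+1)/2$ to $\omega/2$, and every further solve takes nearly linear time. A converse reduction shows that the new exponent cannot be improved without improving dense linear algebra. The algorithm isolates a Cauchy kernel that does not depend on the entries and approximates it by a rational function of Zolotarev type, which makes the matrix sparse on a grid of frequencies.

## 1. Introduction

Image restoration, inference for stationary random fields, and Fourier approximation of scattered data all lead to matrices whose entries depend only on the difference of two grid points. In one dimension these are Toeplitz matrices, and a system of order $N$ can be solved in $O(N\log^2N)$ operations [5, 19]. In $d$ dimensions they are called *$d$-level Toeplitz*. They still have only $O(N)$ parameters and can be applied with the FFT, but whether they admit a *superfast* solver, one of nearly linear cost, has remained open (see, for example, [13, 22]).

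The general direct methods use the structure of one level only. A $d$-level matrix has displacement rank $\alpha=O(N^{1-1/d})$, and the algorithm of Bostan, Jeannerod and Schost [6] takes about $\alpha^{\omega-1}N$ operations, where $\omega$ is the exponent of matrix multiplication. Faster methods require extra hypotheses, such as low Kronecker rank [22]. The cost of Krylov methods depends on the conditioning, and circulant preconditioners lose the superlinear convergence that they give in one dimension [24].

This paper removes a factor $N^{1/d}$ from the cost of the direct methods, and shows that for $d=2$ the result is the best possible relative to dense linear algebra. The method comes from Webb's work on analytic kernels [27]. There, a kernel is factorised into a part that carries the data and a fixed Cauchy transform, and only the Cauchy transform is approximated, using a Zolotarev rational function. A multilevel Toeplitz matrix has a factorisation of the same kind, in which the data form a diagonal matrix.

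Table 1 shows the effect for two levels.

| Method | First solve | Each further solve |
|---|---|---|
| Block Levinson recursion [26] | $N^{5/2}$ | $N^{3/2}$ |
| Displacement structure, classical products [5, 19] | $N^{2}$ | $N^{3/2}$ |
| Displacement structure, fast products [6] | $N^{1.686}$ | $N^{3/2}$ |
| Theorem 1.1, classical products | $N^{3/2}$ | $N$ |
| Theorem 1.1, fast products | $N^{1.186}$ | $N$ |

*Table 1. Costs for a two-level Toeplitz matrix of order $N$, without logarithmic factors, using $\omega<2.372$ [1]. The first three rows count exact arithmetic operations. The last two count bit operations and depend polylogarithmically on the accuracy and the condition number.*

The setting is as follows. Fix integers $d\ge2$ and $s\ge1$, let $n\ge2$, and put $N=n^d$. A *domain* $\Omega$ is a nonempty subset of $\{0,\dots,n-1\}^d$ defined by at most $s$ inequalities $f(x)>0$. Each $f$ is a polynomial of degree at most $s$ with integer coefficients of modulus at most $n^s$. Given complex numbers $t_k$ with $|t_k|\le1$, for $\|k\|_\infty<n$, let
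$$T=(t_{x-y})_{x,y\in\Omega}.$$
With no inequalities, $T$ is a $d$-level Toeplitz matrix of order $N$. Discs and simplices are also domains. The *diagonal sums* of the inverse are
$$\sigma_k=\sum_{x,y\in\Omega,\ x-y=k}T^{-1}(x,y).$$
They form the gradient of $\log\det T$ with respect to the entries.

We assume that $\|T\|\le1$ and $\|T^{-1}\|\le\kappa$ in the spectral norm, where $\kappa\ge2$ is given. The target accuracy is $\varepsilon\in(0,\frac12)$, and right-hand sides have norm one. Costs are bit operations on a random access machine that reads as many digits of the input as it needs. The notation $\widetilde O$ hides a polynomial in $\log(N\kappa/\varepsilon)$, and constants may depend on $d$ and $s$.

Call $\theta\in[2,3]$ *admissible* if two $m\times m$ matrices of $h$-bit integers can be multiplied in $m^\theta\operatorname{poly}(h,\log m)$ bit operations. The value $3$ is admissible, and so is every value in $(\omega,3]$.

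**Theorem 1.1.** *Let $\theta$ be admissible. A deterministic algorithm using*
$$\widetilde O\big(N^{\theta(1-1/d)}\big)$$
*bit operations computes $\log|\det T|$ and all the $\sigma_k$ to within $\varepsilon$. It also produces a representation of $T^{-1}$ with which any system $Tu=b$ is solved, to relative error $\varepsilon$, in $\widetilde O(N^{2(1-1/d)})$ bit operations.*

No definiteness, decay or smoothness is assumed. For $d=2$, the inverse has an approximate representation of nearly linear size that can be applied in nearly linear time, as the Gohberg–Semencul formula provides for $d=1$.

The following is a converse. In it, $\Omega$ is the whole cube, and $G$ is a real $m\times m$ matrix with $\|G\|\le1$ and $\|G^{-1}\|\le\kappa$. Problems for $G$ have the same accuracy conventions as those for $T$.

**Theorem 1.2.** *Let $\beta\le3$ satisfy $\beta(1-1/d)\ge1$.*

1. *Let $d=2$. If the diagonal sums can be computed in time $\widetilde O(N^{\beta/2})$ for every Hermitian positive definite $T$, then $\beta$ is admissible.*
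2. *Let $d=2$. If every Hermitian system $Tu=b$ can be solved in time $\widetilde O(N^{\beta/2})$, then every dense system $Gu=b$ can be solved in time $\widetilde O(m^\beta)$. The same implication holds for logarithms of absolute determinants, and for systems in which both $T$ and $G$ are positive definite.*
3. *Let $d\ge3$. If every Hermitian system $Tu=b$ can be solved in time $\widetilde O(N^{\beta(1-1/d)})$, then every system $Gu=b$ with a bounded number of nonzero entries in each row and column can be solved in expected time $\widetilde O(m^\beta)$.*

Thus, for two levels, computing the diagonal sums of the inverse is equivalent to multiplying matrices of order $\sqrt N$. A superfast two-level solver exists if $\omega=2$, in the sense of cost $N^{1+o(1)}$, and any such solver would solve dense systems in time $m^{2+o(1)}$. For $d\ge3$, a superfast solver would solve arbitrary sparse systems in time $\widetilde O(m^{3/2})$ or less. No subquadratic algorithm is known for that problem [21, 23].

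The closest earlier work uses the Fourier transform of a one-level Toeplitz matrix, which is Cauchy-like [12] and has off-diagonal blocks of low numerical rank. This is the basis of the solvers in [7, 17]. Beckermann, Kressner and Wilber [3] bound the ranks with Zolotarev numbers, building on [4]. Hierarchical compression also inverts the nonuniform Fourier transform in one dimension [28], and Li and Liu [15] extend it to that transform in two dimensions, with cost $N^{3/2}$ up to logarithms. To our knowledge, the band form (2.4) below and Theorems 1.1 and 1.2 are new. Reductions from general to structured systems were used by Kyng and Zhang [14] for other classes of matrices.

Section 2 proves Theorem 1.1 from two lemmas. Section 3 constructs the rational approximation, and Section 4 describes the sparse elimination. Section 5 proves Theorem 1.2, Section 6 gives examples, and Section 7 concludes. Rounding errors are treated in Appendix A.

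## 2. Proof of the Main Theorem

Let $M$ be the least power of two with $M\ge8n$, and regard $\Omega$ as a subset of the torus $\mathbb T=(\mathbb Z/M\mathbb Z)^d$. Functions on $\mathbb T$ are identified with diagonal matrices. Let $F$ be the unitary discrete Fourier transform on $\mathbb T$, and write $\widehat A=FAF^*$.

A matrix indexed by $\mathbb T$ has *bandwidth* $w$ if its entries vanish for pairs at cyclic $\ell^\infty$ distance greater than $w$. Bandwidths add under multiplication. A *trigonometric polynomial of degree* $w$ is a linear combination of the functions $\mathrm e^{2\pi\mathrm ik\cdot x/M}$ with $\|k\|_\infty\le w$. If $p$ is one, then $\widehat p$ has bandwidth $w$.

**Lemma 2.1.** *Let $\chi$ be the indicator function of $\Omega$, and let $\mathcal T=T\oplus I$ on $\mathbb C^{\mathbb T}$. There is a circulant matrix $C$ with $\|C\|\le M^d$ such that*
$$\mathcal T=\chi C\chi+I-\chi. \tag{2.1}$$

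*Proof.* Put $C(x,y)=t_k$ if $x-y\equiv k\pmod M$ with $\|k\|_\infty<n$, and $C(x,y)=0$ otherwise. Since $M\ge2n$, this is well defined, and $C$ agrees with $T$ on $\Omega\times\Omega$. Every entry has modulus at most one, which gives the norm bound. ∎

After the Fourier transform, all the data lie in the diagonal matrix $\widehat C$, while $\widehat\chi$ depends only on the domain. For the cube, $\widehat\chi$ is the $d$-fold tensor power of the matrix with off-diagonal entries
$$\frac{z^{1-n}}{M}\cdot\frac{z^n-\zeta^n}{z-\zeta},\qquad z^M=\zeta^M=1.$$
This is a sum of two diagonally scaled Cauchy kernels. It is the only factor that we approximate.

**Lemma 2.2.** *For $0<\tau<\frac12$ there are real trigonometric polynomials $p,q$ of degree $w=O(\log^2M\log\tau^{-1})$ such that, on $\mathbb T$,*
$$0\le p\le q,\qquad q>0,\qquad |p/q-\chi|\le\tau,\qquad |\log q|=O(\log^2M\log\tau^{-1}).$$
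*Their values can be computed to $\ell$ bits in time $N\operatorname{poly}(\ell,\log(M/\tau))$.*

**Lemma 2.3.** *Let $A$ be a Hermitian matrix indexed by $\mathbb T$, with bandwidth $w\ge1$ and eigenvalues in $[2^{-\ell},2^\ell]$, where $\ell\ge\log_2M$. In time $M^{\theta(d-1)}\operatorname{poly}(w,\ell)$ one can compute, to within $2^{-\ell}$, the number $\log\det A$ and all entries of $A^{-1}$ inside the band. Afterwards, for any $v$ with $\|v\|\le2^\ell$, the vector $A^{-1}v$ can be computed to within $2^{-\ell}$ in time $M^{2(d-1)}\operatorname{poly}(w,\ell)$.*

These lemmas are proved in Sections 3 and 4. To deduce Theorem 1.1, take $\tau=\varepsilon/(12\kappa^2M^{2d})$ in Lemma 2.2, and put
$$\rho=p/q,\qquad \mathcal T_\rho=\rho C\rho+I-\rho.$$
By Lemma 2.1,
$$\|\mathcal T_\rho-\mathcal T\|\le(2M^d+1)\tau\le\frac{\varepsilon}{4\kappa^2M^d}.$$
Since $\|\mathcal T^{-1}\|\le\kappa$, it follows that $\|\mathcal T_\rho\|\le2$, $\|\mathcal T_\rho^{-1}\|\le2\kappa$, and
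$$\|\mathcal T_\rho^{-1}-\mathcal T^{-1}\|\le\frac{\varepsilon}{2M^d}. \tag{2.2}$$
The $M^d$ singular values of $\mathcal T^{-1}\mathcal T_\rho$ lie within $\varepsilon/(4M^d)$ of one, so
$$\big|\log|\det\mathcal T_\rho|-\log|\det T|\big|\le\varepsilon/2. \tag{2.3}$$
It therefore suffices to work with $\mathcal T_\rho$.

Now clear the denominator on both sides. The matrix
$$B:=F\,(q\,\mathcal T_\rho\,q)\,F^*=\widehat p\,\widehat C\,\widehat p+\widehat q\,(\widehat q-\widehat p) \tag{2.4}$$
has bandwidth $2w$, because $\widehat C$ is diagonal. Hence $A=B^*B$ has bandwidth $4w$. By the bound on $\log q$, its eigenvalues lie in $[2^{-\ell},2^\ell]$ for some $\ell=O(\log^2M\log\tau^{-1})$. Both $w$ and $\ell$ are $\widetilde O(1)$. Three FFTs and a bounded number of products of band matrices produce $B$ and $A$ in time $\widetilde O(N)$.

Apply Lemma 2.3 to $A$. Equation (2.4) gives
$$\mathcal T_\rho^{-1}=qF^*A^{-1}B^*Fq,\qquad \log|\det\mathcal T_\rho|=\tfrac12\log\det A-2\sum_{x\in\mathbb T}\log q(x). \tag{2.5}$$
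The second formula and (2.3) give the determinant. To solve $Tu=b$, extend $b$ by zero, apply the first formula, and restrict the result to $\Omega$. By (2.2) the error is at most $\varepsilon/2$. This is also a relative error bound, since $\|T^{-1}b\|\ge1$.

For the diagonal sums, note that every matrix $Y$ indexed by $\mathbb T$ satisfies
$$\widehat Y(\xi,\xi)=M^{-d}\sum_{k\in\mathbb T}\mathrm e^{-2\pi\mathrm i\xi\cdot k/M}\sum_{x-y=k}Y(x,y).$$
For $Y=\mathcal T_\rho^{-1}$ we have $\widehat Y=\widehat q\,A^{-1}(B^*\widehat q)$. The outer factors have bandwidths $w$ and $3w$, so the diagonal of $\widehat Y$ involves only entries of $A^{-1}$ inside the band of width $4w$. Lemma 2.3 supplies these, and one FFT then gives all cyclic diagonal sums of $\mathcal T_\rho^{-1}$. By (2.2) they are within $\varepsilon/2$ of those of $\mathcal T^{-1}$. Because $M\ge2n$, the latter equal the $\sigma_k$, apart from the known contribution $M^d-|\Omega|$ at $k=0$.

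Every factor in (2.4) and (2.5) has norm $2^{O(\ell)}$, and a fixed-point FFT loses $O(\log M)$ bits. Enlarging $\ell$ by a constant factor, and forming $A$ to the working precision of Appendix A, keeps the remaining errors below $\varepsilon/2$. Finally, $M=O(n)$ and $\theta(d-1)\ge2(d-1)\ge d$, so the costs in Lemma 2.3 dominate. This proves Theorem 1.1. ∎

## 3. Zolotarev cutoffs

Zolotarev's problem asks for a rational function that is small on one set and large on another. We need the sets $[\delta,1]$ and $[-1,-\delta]$. The extremal function would improve the degree by only a constant factor, so we use an elementary substitute with geometrically spaced zeros, in the manner of Newman [20].

For integers $J,\nu\ge1$, put $\delta=2^{-J}$ and
$$\phi(u)=\prod_{j=0}^J\left(\frac{u-2^{-j}}{u+2^{-j}}\right)^{\nu},\qquad P(u)=\prod_{j=0}^J(u+2^{-j})^{2\nu},\qquad Q(u)=P(u)+P(-u).$$
Then $P/Q=1/(1+\phi^2)$.

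**Lemma 3.1.** *On $[-1,1]$ we have $0\le P\le Q$ and $2^{-\nu J(J+1)}\le Q\le2^{2\nu(J+1)+1}$. Moreover, $P/Q\ge1-9^{-\nu}$ on $[\delta,1]$, and $P/Q\le9^{-\nu}$ on $[-1,-\delta]$.*

*Proof.* The polynomial $P$ is a square, so $0\le P\le Q$. The bounds on $Q$ follow from $P(0)\le P(|u|)\le Q(u)\le2P(1)$.

Let $u\in[\delta,1]$. Every quotient in the definition of $\phi$ has modulus at most one. For some $j$ we have $2^{-j}\le u\le2^{1-j}$, and that quotient is at most $1/3$. Hence $\phi(u)^2\le9^{-\nu}$, which gives the bound on $[\delta,1]$. The other bound follows from $(P/Q)(-u)=1-(P/Q)(u)$. ∎

Next we describe the domain by trigonometric inequalities that hold with a polynomially small margin.

**Lemma 3.2.** *There are at most $d+s$ real trigonometric polynomials $g_i$ of degree $O(\log M)$ with $|g_i|\le1$, and a number $\delta=2^{-J}$ with $J=O(\log M)$, such that:*

- *at each point of $\Omega$, every $g_i$ is at least $\delta$;*
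- *at each point of $\mathbb T\setminus\Omega$, some $g_i$ is at most $-\delta$.*

*Proof.* For $1\le i\le d$, take
$$g_i(x)=\frac12\left(\cos\frac{\pi(2x_i-n+1)}{M}-\cos\frac{\pi n}{M}\right).$$
The first angle is within $\pi(n-1)/M$ of zero when $0\le x_i\le n-1$. For the other residues $x_i$, it is at least $\pi(n+1)/M$ from $2\pi\mathbb Z$. Thus $g_i$ is positive in the first case and negative in the second, and in both
$$|g_i(x)|\ge\sin\frac{\pi(2n-1)}{2M}\,\sin\frac{\pi}{2M}\ge M^{-2}.$$
These $d$ functions describe the cube.

For the remaining inequalities, let $a_K$ be the sum of the first $K$ nonzero terms of the Taylor series of $\arcsin$. The coefficients of that series are positive and sum to $\pi/2$. Put
$$y_i(x)=\frac{M}{2\pi}\,a_K\!\left(\sin\frac{2\pi x_i}{M}\right).$$
Then $|y_i|\le M/4$ everywhere. On the cube, $0\le2\pi x_i/M\le\pi/4$, so $|y_i(x)-x_i|\le M2^{-K}$.

Each defining polynomial $f$, and its gradient, is bounded by $M^{O(1)}$ on $[-M,M]^d$. We can therefore choose $K=O(\log M)$ so that $|f(y(x))-f(x)|\le1/4$ on the cube. There $f(x)$ is an integer, so $2f(y(x))-1$ is at least $1/2$ if $f(x)>0$, and at most $-1/2$ otherwise. Dividing this trigonometric polynomial by a fixed power of $M$ makes its modulus at most one on $\mathbb T$. This gives one further $g_i$ for each $f$. ∎

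*Proof of Lemma 2.2.* Take $J$ from Lemma 3.2, and let $\nu$ be the least integer with $(d+s)9^{-\nu}\le\tau$. Put
$$p=\prod_iP(g_i),\qquad q=\prod_iQ(g_i).$$
By Lemma 3.1, every factor $P(g_i)/Q(g_i)$ lies in $[0,1]$. On $\Omega$ each is at least $1-9^{-\nu}$, and off $\Omega$ one of them is at most $9^{-\nu}$. Hence $|p/q-\chi|\le\tau$. The degree is $O(\nu J\log M)$, and $|\log q|=O(\nu J^2)$.

At each point, the formulas can be evaluated directly with $\ell+\operatorname{poly}(\log(M/\tau))$ bits. ∎

For the cube, the $g_i$ have degree one and $w=O(\log M\log\tau^{-1})$. A polynomial cutoff would need degree proportional to $n$, by Bernstein's inequality, and (2.4) would then give no sparsity.

## 4. Computation by nested dissection

We prove Lemma 2.3 by nested dissection [2, 11, 16], with the recurrence of [10] for selected entries of the inverse. This section counts matrix products. Appendix A shows that $\operatorname{poly}(\ell)$ bits suffice, and that inverting a dense positive definite block, or finding its determinant, costs as much as $\operatorname{poly}(\ell)$ products.

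If $w\ge M/4$, the order of $A$ is $\operatorname{poly}(w)$ and we treat it as dense. Otherwise, let $W$ be the least power of two with $W\ge w$, and write $M/W=2^L$. Group the indices into cubes of side $W$, called *nodes*. The nodes form the torus $(\mathbb Z/2^L\mathbb Z)^d$, and $A$ couples only nodes at distance at most one.

For $0\le j\le L$, a *$j$-cell* is the image in this torus of a cube $2^ja+\{0,\dots,2^j\}^d$ with $a\in\mathbb Z^d$. Its *interior* is the image of $2^ja+\{1,\dots,2^j-1\}^d$. Let $V_j$ be the set of nodes with at least one coordinate divisible by $2^j$. Let $A_j$ be the Schur complement of $A$ onto $V_j$, so that $A_0=A$.

For $j<L$, split $V_j$ into $V_j\setminus V_{j+1}$ and $V_{j+1}$, and write
$$A_j=\begin{pmatrix}D&R^*\\R&H\end{pmatrix},\qquad Y=RD^{-1}.$$
Then
$$A_{j+1}=H-YR^*,\qquad \det A_j=\det D\,\det A_{j+1}, \tag{4.1}$$
$$A_j^{-1}=\begin{pmatrix}D^{-1}&0\\0&0\end{pmatrix}+\begin{pmatrix}-Y^*\\I\end{pmatrix}A_{j+1}^{-1}\begin{pmatrix}-Y&I\end{pmatrix}. \tag{4.2}$$

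**Lemma 4.1.** *The matrix $A_j$ couples only nodes that lie in a common $j$-cell. The matrix $D$ is block diagonal, with one block $D_\Gamma$ for each $(j+1)$-cell $\Gamma$. The corresponding columns $R_\Gamma$ and $Y_\Gamma$ of $R$ and $Y$ are supported in $\Gamma$.*

*Proof.* The first assertion holds for $j=0$. Suppose that it holds for $j$.

The set $V_j\setminus V_{j+1}$ is the disjoint union of the sets $V_j\cap\operatorname{int}\Gamma$ over all $(j+1)$-cells $\Gamma$. A $j$-cell that meets the interior of $\Gamma$ is contained in $\Gamma$. So $A_j$ couples $V_j\cap\operatorname{int}\Gamma$ only to nodes of $\Gamma$, which proves the assertions about $D$, $R$ and $Y$.

Now $A_{j+1}=H-\sum_\Gamma R_\Gamma D_\Gamma^{-1}R_\Gamma^*$, and each term of the sum is supported in one $(j+1)$-cell. Every $j$-cell lies in a $(j+1)$-cell, so the first assertion holds for $j+1$. ∎

*Proof of Lemma 2.3.* There are $2^{(L-j-1)d}$ cells $\Gamma$ at level $j+1$. Each meets $V_j$ in at most $3d(2^{j+1}+1)^{d-1}$ nodes, and hence in
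$$n_j=O\big(W^d2^{j(d-1)}\big)$$
indices. By Lemma 4.1, step (4.1) requires a bounded number of dense operations of order $n_j$ for each $\Gamma$. The last matrix $A_L$ has order $O(n_L)$ and is treated as dense. Since $\theta(d-1)\ge d$, the total cost is at most $\operatorname{poly}(\ell)$ times
$$\sum_{j=0}^L2^{(L-j)d}\,n_j^\theta=O\big(L\,W^{d\theta}\,2^{L\theta(d-1)}\big)\le M^{\theta(d-1)}\operatorname{poly}(w,\ell). \tag{4.3}$$
This gives $\log\det A$, the blocks $D_\Gamma^{-1}$ and $Y_\Gamma$, and $A_L^{-1}$.

To apply $A^{-1}$ to a vector, use (4.2) recursively. Each stored block is used at most twice, so the cost is (4.3) with $\theta$ replaced by $2$.

For the entries of the inverse, descend from $j=L-1$ to $j=0$. By (4.2) and Lemma 4.1, the block of $A_j^{-1}$ on $\Gamma\cap V_j$ is a bounded number of sums and products of $D_\Gamma^{-1}$, $Y_\Gamma$, $Y_\Gamma^*$ and the block of $A_{j+1}^{-1}$ on $\Gamma\cap V_{j+1}$. That last block is part of one found at the preceding step, or of $A_L^{-1}$. The cost is again (4.3). At $j=0$ we have the entries of $A^{-1}$ for all pairs of nodes in a common $1$-cell, and these include the whole band. ∎

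## 5. Embedding general matrices

We now prove Theorem 1.2. The construction starts from a circulant projection and perturbs it by a Toeplitz matrix whose compression to the null space can be prescribed.

### 5.1. The graph of lines

Let $V$ be the set of points of $\{0,\dots,n-1\}^d$ with exactly one zero coordinate. For $c\in\{1,\dots,n-1\}^d$, let $c^{(i)}\in V$ be $c$ with its $i$th coordinate replaced by zero. Join $c^{(i)}$ to $c^{(j)}$ whenever $i\ne j$. The vertices can be viewed as the axis-parallel lines of a grid, two being adjacent when they cross.

For $v\in\{0,\dots,n-1\}^d$, define the orthonormal Fourier vectors
$$\varphi_v(x)=N^{-1/2}\exp\Big(\frac{2\pi\mathrm i}{n}\sum_{i=1}^dv_i\big(x_i-\tfrac{n-1}{2}\big)\Big).$$
Let $Z$ be the isometry with columns $\varphi_v$, $v\in V$. Both $Z$ and $Z^*$ can be applied with the FFT. Define Hermitian $d$-level Toeplitz matrices
$$\Pi_v=\varphi_v\varphi_v^*,\qquad E_{c,i,j}(x,y)=(x_i-y_i)(x_j-y_j)\,\Pi_c(x,y)\quad(i<j).$$

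**Lemma 5.1.** *The matrix $Z^*E_{c,i,j}Z$ has exactly two nonzero entries, in positions $(c^{(i)},c^{(j)})$ and $(c^{(j)},c^{(i)})$. Both equal*
$$\lambda_{c,i,j}=-\frac{(-1)^{c_i+c_j}}{4\sin(\pi c_i/n)\sin(\pi c_j/n)}.$$

*Proof.* In one dimension, let $X=\operatorname{diag}(0,\dots,n-1)$. The identity $\sum_{x=0}^{n-1}xz^x=n/(z-1)$, valid for $z^n=1\ne z$, gives
$$\varphi_a^*X\varphi_b=\frac{(-1)^{b-a}}{2\mathrm i\sin(\pi(b-a)/n)}\qquad(a\ne b).$$
Also,
$$\varphi_a^*[X,\Pi_c]\varphi_b=(\varphi_a^*X\varphi_b)(\delta_{bc}-\delta_{ac}).$$
The matrix $E_{c,i,j}$ is the tensor product of $[X,\Pi_{c_i}]$, $[X,\Pi_{c_j}]$, and the $\Pi_{c_l}$ for $l\ne i,j$.

Suppose that $u,v\in V$ and $\varphi_u^*E_{c,i,j}\varphi_v\ne0$. Then $u$ and $v$ agree with $c$ outside the coordinates $i$ and $j$. Exactly one of $u_i,v_i$ equals $c_i$, and exactly one of $u_j,v_j$ equals $c_j$. Each of $u$ and $v$ has a zero coordinate, which must be the $i$th or the $j$th. Therefore $\{u,v\}=\{c^{(i)},c^{(j)}\}$. Multiplying the one-dimensional entries gives the stated value. ∎

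**Lemma 5.2.** *Let $K$ be a real symmetric matrix indexed by $V$, whose nonzero off-diagonal entries lie on edges of the graph. Suppose that $\|K\|,\|K^{-1}\|\le\kappa$. There are a number $\eta>0$ with $\log\eta^{-1}=O(\log(N\kappa/\varepsilon))$ and a Hermitian $d$-level Toeplitz matrix $T$ of order $N$ such that $\|T\|\le2$ and*
$$\|\eta T^{-1}-ZK^{-1}Z^*\|\le\varepsilon,\qquad \big|\log|\det T|-\log|\det K|-|V|\log\eta\big|\le\varepsilon.$$
*If $K$ is positive definite, so is $T$. The entries of $T$ can be computed in time $\widetilde O(N)$.*

*Proof.* Put
$$S=\sum_{v\in V}K_{vv}\Pi_v+\sum_{i<j}\sum_c\frac{K_{c^{(i)}c^{(j)}}}{\lambda_{c,i,j}}E_{c,i,j},\qquad T=I-ZZ^*+\eta S.$$
Both are Hermitian and Toeplitz, since $ZZ^*=\sum_{v\in V}\Pi_v$. Their entries are found with a bounded number of FFTs.

Lemma 5.1 gives $Z^*SZ=K$. Since $|\lambda_{c,i,j}|\ge1/4$ and $\|E_{c,i,j}\|\le n^2$, both $\|S\|$ and $\|K^{-1}\|$ are at most $\Lambda=2d^2n^2N\kappa$. With respect to the range of $Z$ and its orthogonal complement,
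$$T=\begin{pmatrix}\eta K&\eta R^*\\\eta R&I+\eta S'\end{pmatrix},\qquad \|R\|,\|S'\|\le\Lambda.$$
For $\eta\le1/(4\Lambda^3)$, the lower right block is positive definite. Its Schur complement is $\eta(K-K')$, where
$$K'=\eta R^*(I+\eta S')^{-1}R,\qquad \|K'\|\le2\eta\Lambda^2\le\frac1{2\Lambda}.$$
So $K-K'$ is invertible, and it is positive definite if $K$ is. The block formulas for the inverse and the determinant bound the two errors in the lemma by $O(\eta\Lambda^4)$ and $O(\eta N\Lambda^3)$. Take $\eta$ to be a small constant multiple of $\varepsilon/(N\Lambda^4)$. ∎

In particular, $\|T^{-1}\|\le(\kappa+1)/\eta$. A Toeplitz algorithm may therefore be applied to $T/2$ with a condition bound and an inverse accuracy that are polynomial in $N\kappa/\varepsilon$. Rounding the entries of $T$ to logarithmically many bits is harmless for the same reason. One Toeplitz solve then gives $K^{-1}v\approx\eta Z^*T^{-1}Zv$.

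### 5.2. Two levels

For $d=2$ and $n=m+1$, the graph is the complete bipartite graph with $m$ vertices on each side, and $N=O(m^2)$.

*Proof of Theorem 1.2(2).* Apply Lemma 5.2 to
$$K=\begin{pmatrix}0&G\\G^{\mathsf T}&0\end{pmatrix}.$$
Then $K^{-1}(b,0)=(0,G^{-1}b)$ and $|\det K|=|\det G|^2$. This proves the assertions for general systems and for determinants.

If $G$ is symmetric positive definite, use instead
$$K=\begin{pmatrix}I&I-G\\I-G&I\end{pmatrix}.$$
This is orthogonally similar to $G\oplus(2I-G)$, so it is positive definite. It satisfies $K^{-1}(b,-b)=(G^{-1}b,-G^{-1}b)$. ∎

*Proof of Theorem 1.2(1).* Let $G_1,G_2$ be matrices of $h$-bit integers of order $m/2$. Put
$$U=\begin{pmatrix}I&G_2\\G_1&0\end{pmatrix},\qquad K=\begin{pmatrix}I&\mu U\\\mu U^{\mathsf T}&I\end{pmatrix},\qquad 0<\mu\le\frac1{2\|U\|}.$$
The eigenvalues of $K$ lie in $[\frac12,\frac32]$. The upper right block of $K^{-1}$ is
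$$-\mu U(I-\mu^2U^{\mathsf T}U)^{-1}=-\mu U-\mu^3UU^{\mathsf T}U+O(\mu^5\|U\|^5).$$
The lower right block of $U$ is zero, and that of $UU^{\mathsf T}U$ is $G_1G_2$. With $\log\mu^{-1}=O(h+\log m)$ large enough, the integer matrix $G_1G_2$ can thus be recovered by rounding, given this block of $K^{-1}$ to $O(h+\log m)$ bits.

Take the positive definite $T$ from Lemma 5.2. By Lemma 5.1,
$$\eta\operatorname{tr}(T^{-1}E_{c,1,2})=2\lambda_{c,1,2}\,(K^{-1})_{c^{(1)}c^{(2)}}+O(Nn^2\varepsilon).$$
On the other hand,
$$\operatorname{tr}(T^{-1}E_{c,1,2})=\frac1N\sum_kk_1k_2\,\mathrm e^{-2\pi\mathrm ic\cdot k/n}\,\sigma_k.$$
One FFT of the weighted diagonal sums gives these traces for all $c$, and hence the required block. It suffices to take $\log\varepsilon^{-1}=O(h+\log m)$, so the total cost is $m^\beta\operatorname{poly}(h,\log m)$. ∎

### 5.3. Three or more levels

For $d\ge3$ the graph is not complete bipartite, but the entries of a sparse matrix can be routed along short disjoint paths. We use random intermediate addresses, following Valiant and Brebner [25].

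*Proof of Theorem 1.2(3).* Suppose that each row and column of $G$ has at most $\Delta$ nonzero entries. Put
$$r=d-1,\qquad g=\lceil m^{1/r}\rceil,\qquad h=4r\Delta g,\qquad n=(3r+1)h+1.$$
Then $N=O(m^{d/(d-1)})$. Label the rows, and likewise the columns, by distinct words in $\{1,\dots,g\}^r$.

For each nonzero entry, form a word $a_1\cdots a_{3r+1}$ consisting of its row label, a connecting word in $\{1,\dots,h\}^{r+1}$, and its column label. For $0\le t\le2r+1$, define $v_t\in V$ as follows. For each $j=t+1,\dots,t+r$, place the value $(j-1)h+a_j$ in coordinate $j\bmod d$, and set the remaining coordinate to zero.

Consecutive vertices are adjacent, since both arise from the point that stores $a_{t+1},\dots,a_{t+d}$. Each $v_t$ determines $t$ and the letters it stores. The vertex $v_0$ depends only on the row, and $v_{2r+1}$ only on the column.

Choose the connecting words one at a time, so that the interior vertices of all paths are distinct. An interior vertex stores $k\ge1$ letters of the connecting word and $r-k$ letters of one label. At most $\Delta g^k$ other paths share those $r-k$ letters. A uniformly random connecting word therefore causes a collision at this vertex with probability at most $\Delta(g/h)^k\le1/(4r)$. There are $2r$ interior vertices, so each trial succeeds with probability at least $1/2$. All paths are found in expected time $\widetilde O(N)$.

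Define $K$ by giving the last edge of the path for $G_{ab}$ the weight $(-1)^rG_{ab}$, and its other edges the weight one. Put zero on the diagonal at all used vertices and one at all unused vertices.

The interior block of each path is the adjacency matrix $H$ of a path on $2r$ vertices. It is invertible, with
$$(H^{-1})_{1,1}=(H^{-1})_{2r,2r}=0,\qquad (H^{-1})_{1,2r}=(-1)^{r-1}.$$
Hence the Schur complement of $K$ onto the row and column vertices is
$$\begin{pmatrix}0&G\\G^{\mathsf T}&0\end{pmatrix}.$$
The eliminated block, its inverse, and its coupling to the other vertices all have bounded norm. So $\|K\|=O(1)$ and $\|K^{-1}\|=O(\kappa)$.

By Lemma 5.2, one Hermitian Toeplitz solve now gives $G^{-1}b$. Its cost is $\widetilde O(N^{\beta(1-1/d)})=\widetilde O(m^\beta)$. ∎

## 6. Examples

### 6.1. Gaussian likelihoods

Let $b$ be a sample of a centred stationary Gaussian field on a planar domain $\Omega$, with covariance matrix $T$. Up to constants, the negative log-likelihood is
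$$\log\det T+b^*T^{-1}b.$$
Its derivative in a Toeplitz direction $(e_{x-y})$ is
$$\sum_ke_k\Big(\sigma_{-k}-\sum_{x-y=k}\overline{u_x}\,u_y\Big),\qquad u=T^{-1}b.$$
The inner sums are a convolution. Theorem 1.1 therefore gives the likelihood and its full gradient, to high accuracy, in time $\widetilde O(N^{\theta/2})$.

If the field has unit variance and is observed with independent noise of variance $\mu$, the condition number is at most $1+N/\mu$. The cost depends only polylogarithmically on $1/\mu$, whatever the smoothness or range of the covariance.

### 6.2. Trigonometric least squares

Given arbitrary points $\vartheta_1,\dots,\vartheta_m\in[0,2\pi)^d$ and data $y_j$, consider minimising
$$\frac1m\sum_{j=1}^m\Big|\sum_{x\in\Omega}u_x\mathrm e^{\mathrm ix\cdot\vartheta_j}-y_j\Big|^2+\mu\|u\|^2,\qquad 0<\mu\le1.$$
The normal matrix has entries
$$t_k=\mu\,\delta_{k,0}+\frac1m\sum_j\mathrm e^{-\mathrm ik\cdot\vartheta_j},$$
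and its eigenvalues lie in $[\mu,N+\mu]$. These entries and the right-hand side can be computed with the nonuniform FFT [9]. After scaling, Theorem 1.1 gives a total cost of $\widetilde O(m+N^{\theta(1-1/d)})$, with $\kappa=1+N/\mu$.

The frequencies may fill a square, a disc or a triangle, and no condition is placed on the points. This includes regularised Fourier extension on an arbitrary planar region, for which the algorithm of [18] costs $O(N^2\log^2N)$.

## 7. Conclusion

A multilevel Toeplitz matrix consists of a diagonal matrix in frequency and a fixed cutoff in space. Replacing the cutoff by a rational function and clearing the denominator gives the band matrix (2.4), which nested dissection inverts at the cost of one product of order $N^{1-1/d}$. In the other direction, a perturbed circulant projection contains an arbitrary dense matrix when $d=2$, and an arbitrary sparse matrix when $d\ge3$.

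The lower bounds are reductions, so they are only as strong as the problems from which they start. For $d=2$, the equivalence with matrix multiplication concerns the diagonal sums. A single solve is shown to be as hard as a dense solve, which is not known to be as hard as a matrix product. For $d\ge3$, a gap remains between the exponent $\omega(1-1/d)$ and the barrier $2(1-1/d)$, unless $\omega=2$.

The algorithm is approximate, and gives no improvement over finite fields or for exponentially ill-conditioned matrices. In exact arithmetic, Krylov methods terminate after about $N^2$ operations, which is fewer than our bound for large $d$, but that count ignores the growth of the numbers involved.

The logarithmic factors here are large, and the method has not been implemented. Keeping $p/q$ in partial fractions, at the price of auxiliary unknowns, would avoid the wide range of $q$ and is a natural first step towards a practical solver.

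## Appendix A. Rounding errors in Lemma 2.3

Only a crude analysis is needed, in the spirit of the logarithmic stability of [8]. Put $\Lambda=2^{\ell+1}M^d$. Every principal submatrix and every Schur complement of $A$ has eigenvalues in $[2^{-\ell},2^\ell]$. They remain in $[\Lambda^{-1},\Lambda]$ after a Hermitian perturbation of norm at most $\Lambda^{-1}$.

We use fixed-point numbers with $h$ fractional bits, and round Hermitian matrices symmetrically. A complex matrix product consists of four exact integer products, followed by addition and rounding.

**Dense inverses.** Let $H$ be Hermitian with eigenvalues in $[\Lambda^{-1},\Lambda]$, and put $R=I-H/\Lambda$. Then $0\le R\le(1-\Lambda^{-2})I$, and
$$H^{-1}=\Lambda^{-1}\prod_{j=0}^{J-1}\big(I+R^{2^j}\big)+H^{-1}R^{2^J}.$$
For $J=O(\ell+\log h)$, the last term is below $2^{-h}$. The powers of $R$ have norm at most one, and the $j$th partial product has norm at most $2^j$. Rounding errors in the $2J$ products are therefore amplified by at most $2^{O(J)}M^{O(1)}$. Using $O(J+\log M)$ guard bits gives $H^{-1}$ to within $O(2^{-h})$.

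**Dense determinants.** Split $H$ into halves, form the Schur complement of the first diagonal block, and apply the same procedure to that block and to the complement. The recursion has depth $O(\log M)$. For a matrix of order $m$, the cost is $\operatorname{poly}(\ell,h)$ times
$$\sum_j2^j(m/2^j)^\theta=O(m^\theta).$$
The leaves are positive numbers in $[\Lambda^{-1},\Lambda]$, and we add their logarithms.

**Propagation.** Call a *stage* one level of elimination (4.1), one level of a forward or backward pass through (4.2), or one depth of the determinant recursion. Each stage consists of a bounded number of sums, products and inversions of block matrices of order at most $M^d$.

All exact inputs and outputs of a stage have entries bounded by $\Lambda^{O(1)}$. This includes the intermediate right-hand sides, which equal $A_j(A^{-1}v)|_{V_j}$. Entrywise and spectral norms differ by a factor of at most $\Lambda$, and
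$$\|H^{-1}-\widetilde H^{-1}\|\le\Lambda^2\|H-\widetilde H\|$$
when both matrices have eigenvalues in $[\Lambda^{-1},\Lambda]$. Hence there is a constant $c$ such that an entrywise input error $e\le\Lambda^{-c}$ produces an output error of at most $\Lambda^c(e+2^{-h})$.

Any chain of dependent stages has length $O(\log M)$, so the final error is at most $\Lambda^{O(\log M)}2^{-h}$. Taking $h=O(\ell\log M)$ sufficiently large keeps every intermediate error below $\Lambda^{-c}$ and the final error below $2^{-\ell}$. Since $\ell\ge\log_2M$, this is $\operatorname{poly}(\ell)$ bits. ∎
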